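# Guaranteed bounds on the density of states of disordered Coulomb systems: the Efros–Shklovskii gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efros and Shklovskii predicted in 1975 that the Coulomb interaction between localized electrons makes the one-particle density of states vanish at the Fermi level, at least as fast as $|\lambda|^{d-1}$ in dimension $d$. We prove this bound for $d=2,3$ in the lattice Coulomb glass whose compensating charges fluctuate at random, however weakly. The bound is uniform in the volume and holds at every strength of the disorder. When the compensating charge is exactly uniform and the site energies have a smooth law, we prove that the density of states still vanishes, with a weaker rate. We also bound the number of localized orbitals near the Fermi level in the Hartree–Fock model with hopping. The proof rests on a convexity argument resembling one used to certify energies in electronic structure calculations.

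## 1. Introduction

In a lightly doped semiconductor at low temperature, electrons are trapped on impurities and interact through an unscreened Coulomb potential. Tunnelling and hopping conduction are then governed by the one-particle density of states $g(\lambda)$, that is, the distribution of the energy needed to add or remove one electron while the others stay in place. Without interaction, $g$ has no particular feature at the Fermi level $\lambda=0$. After Pollak [22] had argued that the interaction depletes it there, Efros and Shklovskii [11, 12] predicted a *Coulomb gap*:

$$g(\lambda)\le C|\lambda|^{d-1},\qquad d=2,3. \tag{1.1}$$

This prediction underlies their law for variable-range hopping. The gap has been observed in tunnelling experiments [16].

Their argument is short. In a ground state, moving an electron from an occupied site $x$ to an empty site $y$ costs $\lambda_y-\lambda_x-|x-y|^{-1}\ge0$. If both energies lie in $[-\varepsilon,\varepsilon]$, the two sites are thus at least $1/(2\varepsilon)$ apart. Were such *soft* sites placed independently, their density would be $O(\varepsilon^d)$. However, the inequality does not constrain two sites with the same occupation, and simulations show that such sites cluster [9]. A proof of (1.1) has to control these clusters in a ground state about which very little is known.

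This article proves (1.1) for the lattice model of [11] with random compensating charges, whose fluctuations may be arbitrarily small (Theorem 4.3). Random fixed charges are the physical source of disorder in compensated semiconductors and in granular arrays [12, 24]. For a uniform background we obtain $g(\lambda)\le C|\lambda|^{1/5}$ if $d=3$ and $g(\lambda)\le C|\log|\lambda||^{-1/2}$ if $d=2$ (Theorems 4.3 and 4.4). In that case we establish the gap but not the predicted exponent. Theorem 3.9 treats localized orbitals in the Hartree–Fock model with hopping.

Our argument resembles the *a posteriori* estimate of Bordignon, Cancès, Dusson, Kemlin, Lainez Reyes and Stamm [5]. These authors expand a mean-field energy exactly around an approximate density matrix and use the tangent inequality of a convex function. This turns spectral information on the linearized Hamiltonian into a guaranteed bound on the energy. Two similar steps appear here, in the opposite direction. Each soft site produces a state whose energy error is certified by an eigenvalue of the linearized Hamiltonian. That state defines an approximate tangent plane to the ground-state energy, seen as a function of applied potentials, and several soft sites produce an approximate corner. A guaranteed bound on the energy then limits the number of corners.

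We now compare with earlier work. The physics literature contains extensive simulations [9, 13, 19] and replica mean-field theories [20]; see [21] for a review. On the mathematical side, disordered Coulomb systems have been studied in the many-body setting [4] and in reduced Hartree–Fock theory [7, 8]. Localization is known for Hartree–Fock models with weak short-range interactions [10, 17]. The Hartree–Fock form of the pair inequality above gives a positive gap in finite systems [3], but no bound on the density of states. Wegner's argument [23] shows only that $g$ is bounded. We know of no earlier proof that $g$ vanishes at the Fermi level.

Several of our tools have classical origins. Lemma 3.5 is a quantitative form of Alexandrov's gradient-image argument (see [2]), applied to the approximate subgradients of [6]. Proposition 3.7 plays the role of Minami's estimate [18]. Shifting the disorder in a whole region is an idea familiar from Aizenman and Wehr [1]. The maximum principle is applied to Coulomb ground states in [15], following an argument of Lieb.

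Section 2 introduces the models. Section 3 develops the tangent inequalities and counts soft sites across length scales. Section 4 derives the pointwise bounds for the classical model. Two auxiliary estimates are proved in the appendices.

## 2. Problem setting

### 2.1. Density matrices and energy

Let $d\in\{2,3\}$ and $\Lambda=\{1,\dots,L\}^d$. We regard $\mathbb Z^d$ as a subset of $\mathbb R^3$ and set $J_{xy}=|x-y|^{-1}$ for $x\ne y$, and $J_{xx}=0$. Functions on $\Lambda$ are extended by zero to $\mathbb Z^d$. A *cube of side $r$* is a translate of $\{0,\dots,r-1\}^d$.

Let $\mathcal M$ be the set of orthogonal projectors of any rank on $\ell^2(\Lambda)$. For a Hermitian matrix $\zeta$ and a real function $f$, we write

$$\rho_\zeta(x)=\zeta_{xx},\qquad D(f)=\tfrac12\langle f,Jf\rangle,\qquad X(\zeta)=\tfrac12\sum_{x,y}J_{xy}|\zeta_{xy}|^2 .$$

Given site energies $\varphi\in\mathbb R^\Lambda$ and compensating charges $q\in\mathbb R^\Lambda$, the Hartree–Fock energy and its minimum are

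$$\mathcal E_{\varphi,q}(\gamma)=\operatorname{Tr}\big((T+\varphi)\gamma\big)+D(\rho_\gamma-q)-X(\gamma),\qquad E_\star(\varphi,q)=\min_{\gamma\in\mathcal M}\mathcal E_{\varphi,q}(\gamma).$$

The hopping matrix $T$ is deterministic and Hermitian, with zero diagonal. The chemical potential is included in $\varphi$, so the Fermi level is $0$. Minimizers are called ground states. If there are several, we fix any measurable choice.

The electrostatic potential, defined on all of $\mathbb Z^d$, and the linearized Hamiltonian are

$$V_\gamma=J(\rho_\gamma-q),\qquad H_\gamma=T+\varphi+V_\gamma-(J_{xy}\gamma_{xy})_{x,y}.$$

We will use the following observation.

**Remark 2.1 (Charges and potentials).** If $w$ is supported in $\Lambda$, then $\mathcal E_{\varphi,q+w}-\mathcal E_{\varphi-Jw,q}$ does not depend on $\gamma$. The data $(\varphi,q+w)$ and $(\varphi-Jw,q)$ have the same ground states and the same linearized Hamiltonians.

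### 2.2. Disorder

Fix $W>0$ and $0<\kappa\le\frac12$. We assume throughout that

$$\sum_y|T_{xy}|^2\le W^2,\qquad |\varphi_x|\le W,\qquad \kappa\le q_x\le1-\kappa\qquad(x\in\Lambda). \tag{2.1}$$

The $\varphi_x$ are i.i.d., the $q_x$ are i.i.d., and the two families are independent. Either family may be constant unless stated otherwise. Each result uses one of the following two assumptions, which also fixes an exponent $\alpha$.

**Assumption C (Charge disorder).** The law of $q_x$ dominates a positive multiple of Lebesgue measure on some interval. We set $\alpha=1$.

**Assumption S (Smooth site disorder).** The law of $\varphi_x$ has a density $f^2$, with $f\in C_c^\infty(\mathbb R;\mathbb R)$. We set $\alpha=1+d/2$.

Constants $c,C>0$ may depend on $d,W,\kappa$, on the two laws, and on the fixed parameters of a statement. They never depend on $L$, on $\varepsilon$ or $\lambda$, or on the sides and positions of cubes.

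### 2.3. Soft sites and density of states

An *orbital* of a ground state $\gamma$ is a normalized common eigenvector $\psi$ of $\gamma$ and $H_\gamma$. Its *energy* is the corresponding eigenvalue of $H_\gamma$.

Fix a localization length $\xi\ge0$. A site $x\in\Lambda$ is *$\varepsilon$-soft* if some orbital $\psi$ with energy in $[-\varepsilon,\varepsilon]$ satisfies

$$\sum_y|y-x|\,|\psi(y)|^2\le\xi. \tag{2.2}$$

We denote by $N_\varepsilon(Q)$ the number of $\varepsilon$-soft sites in $Q$. A vector satisfying (2.2) has at least half of its mass within distance $2\xi$ of $x$. By Bessel's inequality, an orthonormal family of such localized orbitals has at most $2(4\xi+1)^dN_\varepsilon(\Lambda)$ members.

The *classical Coulomb glass* is the case $T=0$. Then $\mathcal E_{\varphi,q}(\gamma)$ is the mean of

$$\sum_x\varphi_x\rho_x+\frac12\sum_{x\ne y}\frac{(\rho_x-q_x)(\rho_y-q_y)}{|x-y|},\qquad\rho\in\{0,1\}^\Lambda, \tag{2.3}$$

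under the determinantal process with kernel $\gamma$. If $\varphi_x$ has a density, (2.3) almost surely has a unique minimizer $\rho$. The ground state is then $\gamma=\operatorname{diag}(\rho)$, and $H_\gamma$ is diagonal with entries $\lambda_x=\varphi_x+V_\gamma(x)$. In this case we take $\xi=0$, so that $x$ is $\varepsilon$-soft exactly when $|\lambda_x|\le\varepsilon$. The density of states is defined by

$$g_L(\lambda)\,d\lambda=L^{-d}\sum_{x\in\Lambda}\mathbb P(\lambda_x\in d\lambda).$$

## 3. *A posteriori* analysis

### 3.1. Abstract analysis

We begin with an exact expansion, analogous to [5, Lemma 3.1] but with an exchange term.

**Lemma 3.1.** *For $\gamma,\gamma'\in\mathcal M$ and $\zeta=\gamma'-\gamma$,*

$$\mathcal E_{\varphi,q}(\gamma')-\mathcal E_{\varphi,q}(\gamma)=\operatorname{Tr}(H_\gamma\zeta)+D(\rho_\zeta)-X(\zeta).$$

*The last two terms cancel if $\zeta$ has rank one.*

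*Proof.* Expand the quadratic forms $D$ and $X$. If $\zeta=\pm|\psi\rangle\langle\psi|$, then $|\zeta_{xy}|^2=\rho_\zeta(x)\rho_\zeta(y)$. ∎

**Corollary 3.2 (Aufbau principle and Koopmans' identity).** *Let $\gamma$ be a ground state. Then $H_\gamma$ commutes with $\gamma$, is nonpositive on $\operatorname{Ran}\gamma$, and is nonnegative on $\operatorname{Ker}\gamma$. For an orbital $\psi$ of energy $\lambda$, set $\gamma^\psi=\gamma+|\psi\rangle\langle\psi|$ if $\gamma\psi=0$, and $\gamma^\psi=\gamma-|\psi\rangle\langle\psi|$ otherwise. Then $\gamma^\psi\in\mathcal M$ and*

$$\mathcal E_{\varphi,q}(\gamma^\psi)-E_\star(\varphi,q)=|\lambda|. \tag{3.1}$$

*Proof.* Stationarity along $e^{isA}\gamma e^{-isA}$ for all Hermitian $A$ gives $[H_\gamma,\gamma]=0$. By Lemma 3.1, adding a unit vector $\psi\in\operatorname{Ker}\gamma$ changes the energy by $\langle\psi,H_\gamma\psi\rangle$. Removing a unit vector $\psi\in\operatorname{Ran}\gamma$ changes it by $-\langle\psi,H_\gamma\psi\rangle$. Both changes are nonnegative. ∎

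The Aufbau principle forces the local charge to oppose any large potential. In Appendix A we deduce the following bound.

**Lemma 3.3 (Bound on the potential).** *There is $M=M(W,\kappa)\ge1$ with the following property. If (2.1) holds with $|\varphi_x|\le W$ relaxed to $|\varphi_x|\le W+1$, then every ground state satisfies $|V_\gamma|\le M$ on $\mathbb Z^d$.*

In contrast with [5], our energy is not convex in $\gamma$. We therefore apply the tangent inequality to its Legendre transform, as in Lieb's formulation of density functional theory [14]. Fix $(\varphi,q)$ satisfying (2.1). For a finitely supported $w:\mathbb Z^d\to\mathbb R$, set

$$\mathcal G(w)=\max_{\gamma\in\mathcal M}\big\{\langle w,V_\gamma\rangle-\mathcal E_{\varphi,q}(\gamma)\big\}=-E_\star(\varphi-Jw,q)-\langle Jw,q\rangle .$$

This is a convex function of $w$.

**Corollary 3.4 (Guaranteed bounds on the energy).** *If $\mathcal E_{\varphi-Jw,q}(\gamma)\le E_\star(\varphi-Jw,q)+\varepsilon$, then for all $w'$,*

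$$\mathcal G(w')\ge\mathcal G(w)+\langle w'-w,V_\gamma\rangle-\varepsilon. \tag{3.2}$$

*Moreover, if $\|Jw\|_\infty\le1$ and $\|Jw'\|_\infty\le1$, then*

$$|\mathcal G(w')-\mathcal G(w)|\le M\|w'-w\|_1. \tag{3.3}$$

*Proof.* The first hypothesis reads $\langle w,V_\gamma\rangle-\mathcal E_{\varphi,q}(\gamma)\ge\mathcal G(w)-\varepsilon$. Using $\gamma$ as a trial state for $\mathcal G(w')$ gives (3.2). For (3.3), take $\varepsilon=0$, apply Lemma 3.3, and then exchange $w$ and $w'$. ∎

The long range of the interaction enters through (3.3). A potential of order one on a cube of side $r$ is created by a charge of order $r$, which is the capacitance of the cube. The right-hand side of (3.3) is then of order $r$ instead of $r^d$.

### 3.2. Approximate corners of a convex function

For a convex function $G:\mathbb R^m\to\mathbb R$ and $\varepsilon>0$, consider the convex set

$$\partial_\varepsilon G(t)=\{\beta\in\mathbb R^m:\ G(s)\ge G(t)+\beta\cdot(s-t)-\varepsilon\ \text{ for all }s\}.$$

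**Lemma 3.5.** *Suppose that $G$ is $\Gamma$-Lipschitz on $\{|t|<2R_0\}$, and let $0<\varrho\le\Gamma$. Let $\mathcal C$ be the set of $t$ with $|t|\le R_0$ such that $\partial_\varepsilon G(t)$ contains a closed ball of radius $\varrho$. Then the outer measure of $\mathcal C$ is at most $v_m(10\,\varepsilon\Gamma/\varrho^2)^m$, where $v_m$ is the volume of the unit ball.*

*Proof.* The claim is trivial if $2\varepsilon/\varrho\ge R_0$, so assume the contrary. For $t\in\mathcal C$, let $\beta_t$ be the centre of such a ball, and let $B_t$ be the ball of centre $\beta_t$ and radius $\varrho/2$. For $\beta\in B_t$ and all $s$,

$$G(s)-\beta\cdot s\ \ge\ G(t)-\beta\cdot t+\tfrac\varrho2|s-t|-\varepsilon .$$

Hence $s\mapsto G(s)-\beta\cdot s$ attains its minimum, and all its minimizers lie within distance $2\varepsilon/\varrho$ of $t$.

This has two consequences. First, $\beta$ is a subgradient of $G$ at a point of $\{|s|<2R_0\}$, so $|\beta|\le\Gamma$. Second, $B_t$ and $B_{t'}$ are disjoint if $|t-t'|>4\varepsilon/\varrho$. Comparing volumes, a $5\varepsilon/\varrho$-separated subset of $\mathcal C$ has at most $(2\Gamma/\varrho)^m$ points. The balls of radius $5\varepsilon/\varrho$ centred on a maximal such subset cover $\mathcal C$. ∎

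### 3.3. Bounds at a single length scale

Let $Q$ be a cube of side $r$, and let $Q^+=\{x:\operatorname{dist}(x,Q)\le r\}$. A *gate* for $Q$, with constant $C_0\ge1$, is a finitely supported function $w$ such that

$$\|w\|_1\le C_0r,\qquad Jw\ge\frac1{C_0}\ \text{ on }Q^+,\qquad |Jw(x)|\le\frac{C_0}{1+\operatorname{dist}(x,Q)/r}\ \text{ on }\mathbb Z^d. \tag{3.4}$$

Given cubes $Q_1,\dots,Q_m$, let $\mathcal A$ be the set of data $(\varphi,q)$ for which some ground state has an $\varepsilon$-soft site in every $Q_a$. This set is closed, because $\mathcal M$ and the unit sphere of $\ell^2(\Lambda)$ are compact.

**Proposition 3.6.** *Given $m$, $C_0$ and $\xi$, there are $K,r_0,t_0,C>0$ with the following property. Let $Q_1,\dots,Q_m$ be cubes of side $r\ge r_0$ at mutual distances at least $Kr$, with gates $w_1,\dots,w_m$. Write $w_t=\sum_at_aw_a$. Then, for all $(\varphi,q)$ satisfying (2.1),*

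$$\big|\{t\in[-t_0,t_0]^m:\ (\varphi-Jw_t,q)\in\mathcal A\}\big|\le C(\varepsilon r)^m .$$

*Proof.* Set $G(t)=\mathcal G(w_t)$, $t_0=1/(2mC_0)$ and $R_0=\sqrt m\,t_0$. If $|t|\le2R_0$, then $\|Jw_t\|_\infty\le1$. By (3.3), $G$ is Lipschitz on this ball with constant $\Gamma=\sqrt m\,MC_0r$.

Suppose that $(\varphi-Jw_t,q)\in\mathcal A$. Let $\gamma$ be a corresponding ground state, and let $\psi_b$ be an orbital associated with a soft site of $Q_b$. By (3.1) and (3.2), each of the states $\gamma,\gamma^{\psi_1},\dots,\gamma^{\psi_m}$ gives an element of $\partial_\varepsilon G(t)$. The first is $\beta=(\langle w_a,V_\gamma\rangle)_a$. The others are obtained by adding to $\beta$, with a sign, one column of the matrix

$$\Theta_{ab}=\langle Jw_a,|\psi_b|^2\rangle .$$

By (2.2), the mass of $\psi_b$ outside $Q_b^+$ is at most $\xi/r$. Thus (3.4) gives

$$\Theta_{bb}\ge\frac{1-\xi/r}{C_0}-\frac{C_0\xi}r,\qquad |\Theta_{ab}|\le\frac{C_0}K+\frac{C_0\xi}r\quad(a\ne b).$$

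For $K$ and $r_0$ large, $\Theta_{bb}\ge1/(2C_0)$ and $|\Theta_{ab}|\le1/(4mC_0)$, so $\|\Theta^{-1}\|\le4C_0$. The simplex spanned by our $m+1$ points therefore contains a ball of radius $\varrho=\varrho(m,C_0)\in(0,1]$. Since $\partial_\varepsilon G(t)$ is convex, Lemma 3.5 applies. ∎

We now realize the gates as shifts of the disorder.

**Proposition 3.7.** *Let Assumption C or S hold. For each $m$ there are $K,r_0,C,c>0$ such that, for cubes $Q_1,\dots,Q_m\subset\Lambda$ of side $r\ge r_0$ at mutual distances at least $Kr$,*

$$\mathbb P\big(N_\varepsilon(Q_a)\ge1\text{ for all }a\big)\le C(\varepsilon r^\alpha)^m+me^{-cr}.$$

*Proof.* We use Lemma B.1, which converts the measure bound of Proposition 3.6 into a probability bound. We also use the elementary estimate

$$J\mathbf 1_Q(x)\le\frac{Cr^{d-1}}{1+\operatorname{dist}(x,Q)/r} \tag{3.5}$$

for a cube $Q$ of side $r$.

*Under Assumption C.* Write the law of $q_x$ as $\theta f(s)^2\,ds+(1-\theta)\nu$, where $0<\theta<1$, $f\in C_c^\infty$ is real with $\int f^2=1$, and $\nu$ is a probability measure. Equivalently, each site is marked independently with probability $\theta$, and the marked charges have density $f^2$. Let $S_a$ be the set of marked sites of $Q_a$. By Hoeffding's inequality, all the $S_a$ have at least $\theta r^d/2$ points, except with probability $me^{-cr^d}$.

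Condition on such marks, on $\varphi$ and on the unmarked charges, and set

$$w_a=r^{1-d}\,\mathbf 1_{S_a}.$$

On $Q_a^+$ we have $Jw_a\ge r^{-d}(|S_a|-1)/(1+\sqrt d)$. Together with (3.5), this shows that $w_a$ is a gate for large $r$, with a constant depending only on $\theta$. Moreover $\|w_a\|_2^2\le r^{2-d}\le1$. By Remark 2.1, shifting $q$ by $w_t$ is equivalent to shifting $\varphi$ by $-Jw_t$. Lemma B.1, applied to the marked charges with $\delta=t_0$, bounds the conditional probability by $C(\varepsilon r)^m$.

*Under Assumption S.* For $Q=z+\{0,\dots,r-1\}^d$ with $r\ge2$, let $Q'=z+\{0,\dots,K_0r-1\}^d$ and

$$w=r\Big(\frac{\mathbf 1_Q}{|Q|}-\frac{\mathbf 1_{Q'}}{|Q'|}\Big). \tag{3.6}$$

The potential of the first term is at least $1/4$ on $Q^+$. By (3.5), that of the second is at most $1/8$ in modulus if $K_0$ is a large fixed integer. Since $w$ has total charge zero, we also have $|Jw(x)|\le C(1+\operatorname{dist}(x,Q)/r)^{-2}$. Thus $w$ is a gate, and $\|Jw\|_2\le Cr^{d/2}$.

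Condition on $q$ and apply Lemma B.1 to $\varphi$, with the directions $-Jw_a|_\Lambda$ and $\delta=cr^{-d/2}$. This gives the bound $C(\varepsilon r^{1+d/2})^m$. ∎

### 3.4. Bounds across length scales

Proposition 3.7 says nothing about the number of soft sites within one cube. However, $m$ is arbitrary, and this prevents a cluster of soft sites from branching much as the scale decreases.

**Lemma 3.8.** *Let Assumption C or S hold, and let $\eta,A>0$. There is $C_1$ with the following property. Let $1\le\ell\le R$ be powers of two with $\varepsilon R^\alpha\le1$. Partition a cube $Q\subset\Lambda$ of side $R$ into cubes of side $R/\ell$, and let $Z_\ell$ be the number of these that contain an $\varepsilon$-soft site. Then*

$$\mathbb P(Z_\ell>C_1\ell^\eta)\le C_1\ell^{-A}.$$

*Proof.* Fix integers $n>\max(2d,2d^2/\eta)$ and $m\ge n(1+A/d)$, and take $K,r_0$ from Proposition 3.7. Let $b$ be the largest power of two with $b^n\le\ell$. We may assume $b\ge r_0$, since otherwise $\ell$ is bounded.

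For $0\le j\le n$, partition $Q$ into cubes of side $r_j=Rb^{-j}$, called cubes of generation $j$. Each cube of generation $j-1$ has $b^d$ children. Call a cube *active* if it contains a soft site.

Let $2d\le j\le n-1$. Then $r_j\ge b$ and $\varepsilon r_j^\alpha\le b^{-2d}$. Suppose that a cube of generation $j-1$ has at least $m_1=m(2K+3)^d$ active children. A greedy choice then gives $m$ of them at mutual distances at least $Kr_j$. By Proposition 3.7, this has probability at most

$$b^{dm}\big(Cb^{-2dm}+me^{-cb}\big)\le Cb^{-dm}.$$

There are at most $n\ell^d$ parent cubes to consider, and $b>\ell^{1/n}/2$. Hence none of them has $m_1$ or more active children, except with probability $C\ell^{d-dm/n}\le C\ell^{-A}$.

For the remaining $2d$ values of $j\in\{1,\dots,n\}$ we bound the number of active children by $b^d$. Finally, a cube of generation $n$ contains at most $2^{dn}$ cubes of side $R/\ell$. Outside the exceptional event we thus have

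$$Z_\ell\le 2^{dn}m_1^n\,b^{2d^2}\le C\ell^\eta.\qquad∎$$

Let $L^{-\alpha}\le\varepsilon\le1$, and let $R$ be the largest power of two not exceeding $\varepsilon^{-1/\alpha}$. Lemma 3.8 with $\ell=R$ and $A=d$ gives $\mathbb E N_\varepsilon(Q)\le CR^\eta$. Since $R\le L$, the box $\Lambda$ is covered by at most $(2L/R)^d$ cubes of side $R$ contained in it. We have obtained the following result.

**Theorem 3.9 (Coulomb gap for localized Hartree–Fock orbitals).** *Let Assumption C or S hold, and let $\xi\ge0$ and $\eta>0$. For every hopping matrix satisfying (2.1) and all $L^{-\alpha}\le\varepsilon\le1$,*

$$\boxed{\,L^{-d}\,\mathbb E N_\varepsilon(\Lambda)\le C\varepsilon^{d/\alpha-\eta}.\,}$$

Under Assumption C the exponent is $d-\eta$, and the law of the site energies is arbitrary. It may in particular be uniform on an interval.

## 4. The Coulomb gap of the classical model

We now remove the loss $\eta$ and pass to pointwise bounds. In this section $T=0$ and $\xi=0$, and the following assumption is in force.

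**Assumption L.** The law of $\varphi_x$ has a density $p$ such that $\sqrt p$ is Lipschitz on $\mathbb R$, with constant $c_1$.

This holds for every compactly supported $C^2$ density. In particular, it follows from Assumption S.

### 4.1. Comparison of energy windows

Let $x_1,\dots,x_k$ be distinct sites. Condition on $q$ and on all the other site energies. For $\sigma\in\{\pm1\}^k$, minimize (2.3) under the constraint that $x_i$ is empty if $\sigma_i=1$ and occupied if $\sigma_i=-1$. The minimizer $\rho^\sigma$ is almost surely unique and does not depend on $\varphi_{x_1},\dots,\varphi_{x_k}$. Let $v_i^\sigma$ be its potential at $x_i$, and use the coordinates

$$s_i=\sigma_i(\varphi_{x_i}+v_i^\sigma).$$

Let $\mathcal U_\sigma$ be the set of $s$ for which $\rho^\sigma$ is a ground state. By Corollary 3.2, $\mathcal U_\sigma\subset[0,\infty)^k$, and $s_i=|\lambda_{x_i}|$ almost everywhere on this set. The energy of $\rho^{\sigma'}$ minus that of $\rho^\sigma$ equals $\sum_{i:\sigma_i'\ne\sigma_i}s_i$ plus a constant. Therefore

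$$s\in\mathcal U_\sigma\ \text{ and }\ s_i'\ge s_i\text{ for all }i\quad\Longrightarrow\quad s'\in\mathcal U_\sigma. \tag{4.1}$$

The conditional law of the occupation pattern and of $(|\lambda_{x_i}|)_i$ has density

$$\mathbf 1_{\mathcal U_\sigma}(s)\prod_{i=1}^kp(\sigma_is_i-v_i^\sigma). \tag{4.2}$$

For $k=1$, averaging (4.2) defines $g_L(\lambda)$ for every $\lambda\ne0$ and shows that $g_L\le\|p\|_\infty$.

**Lemma 4.1.** *For $0<|\lambda|\le e$,*

$$g_L(\lambda)\le\frac{2\,\mathbb EN_{2e}(\Lambda)}{eL^d}+8c_1^2e^2. \tag{4.3}$$

*For $0<\varepsilon\le\delta$, $k\ge1$ and $Q\subset\Lambda$,*

$$\mathbb P\big(N_\varepsilon(Q)\ge2k\big)\le\Big(\frac{4\varepsilon}\delta\Big)^k\,\mathbb E\big[N_\delta(Q)^k\big]+\big(8c_1^2\,\varepsilon\delta^2|Q|\big)^k. \tag{4.4}$$

*Proof.* Assumption L gives $p(a)\le2p(a')+2c_1^2|a-a'|^2$. By (4.1) and (4.2) with $k=1$,

$$g_L(\pm s)\le2g_L(\pm s')+8c_1^2e^2\qquad\text{for }0<s\le e\le s'\le2e.$$

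Averaging over $s'$ proves (4.3).

Call a site $x$ *regular* if $p(\varphi_x)\ge4c_1^2\delta^2$. In that case $p(a)\ge p(\varphi_x)/4$ whenever $|a-\varphi_x|\le\delta$. The substitution $s'=(\delta/\varepsilon)s$ in (4.2), together with (4.1), yields

$$\mathbb P(\text{all }x_i\text{ are }\varepsilon\text{-soft and regular})\le(4\varepsilon/\delta)^k\,\mathbb P(\text{all }x_i\text{ are }\delta\text{-soft}).$$

Directly from (4.2), the probability that all the $x_i$ are $\varepsilon$-soft and none is regular is at most $(8c_1^2\varepsilon\delta^2)^k$. Among $2k$ soft sites, either $k$ are regular or $k$ are not. Summing over the $k$-element subsets of $Q$ proves (4.4). ∎

### 4.2. The Efros–Shklovskii bound

**Proposition 4.2.** *Let Assumption C or S hold. For every cube $Q\subset\Lambda$ whose side $R$ is a power of two,*

$$\mathbb E N_{R^{-\alpha}}(Q)\le C.$$

*Proof.* Write $Y(Q)=N_{R^{-\alpha}}(Q)$ and $k=4d$. Define $\mathcal K\ge1$ by

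$$\mathcal K^k=1+\max_Q\mathbb E\big[Y(Q)^k\big],$$

where the maximum runs over all such cubes, of all sides. It is finite because $\Lambda$ is finite. We show that $\mathcal K$ is bounded independently of $L$.

Fix $Q$, set $\varepsilon=R^{-\alpha}$, and let $\ell\le R$ be a power of two. Apply (4.4) to a subcube $\widetilde Q$ of side $r=R/\ell$, with $\delta=r^{-\alpha}$. Since $\varepsilon/\delta\le1/\ell$ and $\delta^3r^d\le1$, we get

$$\mathbb P\big(N_\varepsilon(\widetilde Q)\ge2k\big)\le C(\mathcal K/\ell)^k.$$

Take $C_1$ from Lemma 3.8 with $\eta=1/8$ and $A=dk$, and set $y_\ell=2kC_1\ell^{1/8}$. If $Y(Q)>y_\ell$, then either $Z_\ell>C_1\ell^{1/8}$, or one of the $\ell^d$ subcubes contains at least $2k$ soft sites. Hence

$$\mathbb P\big(Y(Q)>y_\ell\big)\le C_1\ell^{-dk}+C\ell^d(\mathcal K/\ell)^k. \tag{4.5}$$

For $\ell=R$ the subcubes are single sites, and the last term can be dropped.

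Let $\ell_0$ be the smallest power of two with $\ell_0\ge\mathcal K^2$. For $\ell\ge\ell_0$, the right-hand side of (4.5) is at most $C\ell^{-d}$, while $y_{2\ell}^k\le C\ell^{d/2}$. Using $Y(Q)\le R^d$ and summing over powers of two, we find

$$\begin{aligned}\mathbb E\big[Y(Q)^k\big]&\le y_{\ell_0}^k+\sum_{\ell_0\le\ell<R}y_{2\ell}^k\,\mathbb P\big(Y(Q)>y_\ell\big)+R^{dk}\,\mathbb P\big(Y(Q)>y_R\big)\\&\le C\mathcal K^{k/4}+C .\end{aligned}$$

Taking the maximum over $Q$ gives $\mathcal K^k\le C\mathcal K^{k/4}+C$, so $\mathcal K\le C$. ∎

Now set $e=|\lambda|+L^{-\alpha}$ and suppose that $e\le1/2$. Let $R$ be the largest power of two with $R^{-\alpha}\ge2e$. Then $R\le L$. Covering $\Lambda$ by cubes of side $R$ and using Proposition 4.2, we obtain

$$L^{-d}\,\mathbb EN_{2e}(\Lambda)\le CR^{-d}\le Ce^{d/\alpha}.$$

Since $d/\alpha-1\le2$, (4.3) gives $g_L(\lambda)\le Ce^{d/\alpha-1}$. For $e>1/2$, this bound follows from $g_L\le\|p\|_\infty$. This proves our main result.

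**Theorem 4.3 (Efros–Shklovskii bound).** *Consider the classical Coulomb glass (2.3) in dimension $d\in\{2,3\}$. Under Assumptions L and C, for all $L\ge1$ and $\lambda\ne0$,*

$$\boxed{\,g_L(\lambda)\le C\Big(|\lambda|+\frac1L\Big)^{d-1}.\,}$$

*Under Assumption S alone, which allows a uniform background, and for $d=3$,*

$$g_L(\lambda)\le C\big(|\lambda|^{1/5}+L^{-1/2}\big).$$

In the first case, every weak limit of $g_L(\lambda)\,d\lambda$ as $L\to\infty$ has a density satisfying (1.1).

### 4.3. Uniform background in dimension two

Under Assumption S with $d=2$ we have $d/\alpha=1$, so the preceding argument only shows that $g_L$ is bounded. We gain a logarithm because a bounded potential cannot fluctuate at every length scale.

**Theorem 4.4.** *Let $d=2$ and let Assumption S hold. For all $L\ge1$ and $\lambda\ne0$, with $e=|\lambda|+1/L$,*

$$g_L(\lambda)\le\frac C{\sqrt{\log(2+1/e)}}.$$

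*Proof.* We may assume that $\varepsilon=2e$ is small. Let $r$ be a power of two with $2\le r\le\varepsilon^{-1/4}$; in particular $r\le L$. Consider a cube $Q=z+\{0,\dots,r-1\}^2$ that meets $\Lambda$. Let $w$ be the gate (3.6), and set $u=Jw|_\Lambda$ and $G(t)=\mathcal G(tw)$. Finally, let $Y_{z,r}=\langle w,V_\gamma\rangle$, where $\gamma$ is the ground state.

*Step 1: one cube.* If $Q$ contains a soft site, (3.1) and (3.2) give an exact subgradient and an $\varepsilon$-subgradient of $G$ at $0$ that differ by at least $1/C_0$. With $\tau=2C_0\varepsilon$, it follows that

$$G(\tau)+G(-\tau)-2G(0)\ge\varepsilon\,\mathbf 1_{\{N_\varepsilon(Q)\ge1\}}. \tag{4.6}$$

Let $P=\Psi^2$ be the joint density of $\varphi$, as in Appendix B, and let $\overline G=\mathbb EG$. By (3.2), $G'(t)=Y_{z,r}(\varphi-tu,q)$ for almost every $t$. Hence

$$\overline G\,'(t)=\mathbb E_q\int Y_{z,r}(\varphi,q)\,P(\varphi+tu)\,d\varphi .$$

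For $|t|\le\tau$, Lemma 3.3 gives $|Y_{z,r}|\le Cr$ on the support of the integrand. We differentiate under the integral and use (B.1) with $\|u\|_2\le Cr$. This yields

$$|\overline G\,''(0)|\le Cr\,\big(\mathbb EY_{z,r}^2\big)^{1/2},\qquad|\overline G\,'''(t)|\le Cr^3\quad(|t|\le\tau).$$

By (4.2) with $k=2$, the number $N=N_\varepsilon(Q)$ satisfies $\mathbb E[N(N-1)]\le C\varepsilon^2r^4$. Since $N\le\mathbf 1_{\{N\ge1\}}+N(N-1)$, taking expectations in (4.6) gives

$$\mathbb EN_\varepsilon(Q)\le C\varepsilon r\,\big(\mathbb EY_{z,r}^2\big)^{1/2}+C\varepsilon^2r^4 .$$

Each site lies in $r^2$ of these cubes, and there are at most $4L^2$ of them. Summing over $z$ and using the Cauchy–Schwarz inequality, we get

$$L^{-2}\,\mathbb EN_\varepsilon(\Lambda)\le C\varepsilon\sqrt{F_r}+C\varepsilon^{3/2},\qquad F_r=L^{-2}\sum_z\mathbb E\big[(Y_{z,r}/r)^2\big]. \tag{4.7}$$

*Step 2: choice of the scale.* Let $a_r$ be the normalized indicator of $\{-r+1,\dots,0\}^2$. Then $Y_{z,r}/r=\big((a_r-a_{K_0r})*V_\gamma\big)(z)$. For $\omega\in[-\pi,\pi]^2$,

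$$|\hat a_r(\omega)-\hat a_{K_0r}(\omega)|\le C\min\big(r|\omega|,(r|\omega|)^{-1}\big).$$

The squares of the right-hand side have a bounded sum over powers of two $r$, uniformly in $\omega$. Only the values of $V_\gamma$ in a box of side $CL$ enter $F_r$, and they are bounded by $M$. Plancherel's identity thus gives $\sum_rF_r\le C$.

There are at least $c\log(1/\varepsilon)$ admissible values of $r$, so one of them satisfies $F_r\le C/\log(1/\varepsilon)$. We insert this in (4.7) and conclude with (4.3). ∎

### 4.4. Summary of the bounds and conclusion

Table 1 collects the results in the limit $L\to\infty$.

**Table 1.** Bounds near the Fermi level, up to constants.

| Model | Assumptions | Quantity | $d=2$ | $d=3$ |
|---|---|---|---|---|
| classical, random background | C and L | $g(\lambda)$ | $\lvert\lambda\rvert$ | $\lambda^2$ |
| classical, uniform background allowed | S | $g(\lambda)$ | $\lvert\log\lvert\lambda\rvert\rvert^{-1/2}$ | $\lvert\lambda\rvert^{1/5}$ |
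| Hartree–Fock, random background | C | density of $\varepsilon$-soft sites | $\varepsilon^{2-\eta}$ | $\varepsilon^{3-\eta}$ |

The first line is the Efros–Shklovskii bound. Its proof uses neither decay of correlations nor uniqueness of the infinite-volume ground state.

The weaker rates in the second line have a single cause. Independent site energies allow a gate to be shifted only by an amount of order $r^{-d/2}$, whereas random charges allow a shift of order one. We have not proved the exponent $d-1$ for an exactly uniform background. Our constants also depend on the disorder, and we do not treat lower bounds on $g$, unbounded site energies, or random impurity positions.

## Appendix A. Bound on the electrostatic potential

We prove Lemma 3.3. Let $c_x=\rho_\gamma(x)-q_x\in[-1,1]$ and $e_x=\varphi_x+V_\gamma(x)$ for $x\in\Lambda$.

*Step 1: the charge opposes the potential.* Since $J_{xy}\le1$, (2.1) gives $\|(H_\gamma-e_x)\delta_x\|\le W+1$. If $e_x>0$, Corollary 3.2 yields

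$$e_x\sqrt{\rho_\gamma(x)}=e_x\|\gamma\delta_x\|\le\|(H_\gamma-e_x)\gamma\delta_x\|\le W+1 .$$

In the same way, $|e_x|\sqrt{1-\rho_\gamma(x)}\le W+1$ if $e_x<0$. Set $M_0=(W+1)(1+\kappa^{-1/2})$. Then

$$c_x>0\ \Longrightarrow\ V_\gamma(x)\le M_0,\qquad c_x<0\ \Longrightarrow\ V_\gamma(x)\ge-M_0. \tag{A.1}$$

*Step 2: the maximum principle.* Spread each charge uniformly over the sphere of radius $1/2$ in $\mathbb R^3$ centred at its site. The resulting potential is

$$U(z)=\sum_{x\in\Lambda}\frac{c_x}{\max(|z-x|,1/2)} .$$

It is continuous and tends to zero at infinity. It equals $V_\gamma(x)+2c_x$ at $x\in\Lambda$, and $V_\gamma(x)$ at $x\in\mathbb Z^d\setminus\Lambda$. It therefore suffices to bound $S=\max|U|$.

By the symmetry of (A.1), we may assume $S=\max U>0$. The function $U$ is subharmonic away from the spheres that carry positive charge. If the compact set $\{U=S\}$ did not meet these spheres, it would be open by the strong maximum principle, which is impossible. Hence $U(z_0)=S$ for some $z_0$ and some site $x$ with $|z_0-x|=1/2$ and $c_x>0$.

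*Step 3: comparison with the centre.* Let $a=4+\sqrt S$. Write $U=U_1+U_2$, where $U_1$ collects the sites within distance $a$ of $z_0$. Summing over the lattice gives $|U_1|\le Ca^2$ and $|\nabla U_1|\le Ca$. The function $U_2$ is harmonic in the ball of centre $z_0$ and radius $a-1/2$, and it is bounded by $S+Ca^2$. The interior gradient estimate gives $|\nabla U_2|\le Ca$ within distance $1$ of $z_0$. By (A.1),

$$S\le U(x)+Ca\le M_0+2+C(4+\sqrt S).$$

This bounds $S$ in terms of $M_0$. ∎

## Appendix B. Averaging over shifts of the disorder

Let $f\in C_c^\infty(\mathbb R;\mathbb R)$ with $\int f^2=1$, and let $I$ be a finite set. Put $\Psi(\omega)=\prod_{i\in I}f(\omega_i)$ and $P=\Psi^2$. For $u_1,\dots,u_j\in\mathbb R^I$,

$$\|\partial_{u_1}\cdots\partial_{u_j}\Psi\|_{L^2}\le C\prod_{a=1}^j\|u_a\|_2, \tag{B.1}$$

where $C$ depends only on $f$ and $j$.

Indeed, by Plancherel's identity the square of the left-hand side is $\mathbb E\prod_a(u_a\cdot\chi)^2$, where the $\chi_i$ are independent with density $|\hat f|^2$. These variables are symmetric and have moments of all orders. Expanding the power therefore gives $\mathbb E(u\cdot\chi)^{2j}\le C\|u\|_2^{2j}$, and (B.1) follows from Hölder's inequality.

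**Lemma B.1.** *Let $u_1,\dots,u_m\in\mathbb R^I$ and $\delta>0$ satisfy $\delta\|u_a\|_2\le1$, and write $u_t=\sum_at_au_a$. Let $\mathcal B\subset\operatorname{supp}P$ be a Borel set such that*

$$\big|\{t\in[-\delta,\delta]^m:\ \omega+u_t\in\mathcal B\}\big|\le v\qquad\text{for all }\omega\in\mathcal B.$$

*Then $\int_{\mathcal B}P\le Cv\,\delta^{-m}$, where $C$ depends only on $f$ and $m$.*

*Proof.* For every $\omega\in\mathbb R^I$, the set $\{t\in[0,\delta]^m:\omega+u_t\in\mathcal B\}$ has measure at most $v$. If it is nonempty, this follows by recentring at one of its points. By translation invariance of Lebesgue measure,

$$\delta^m\int_{\mathcal B}P=\int_{\mathbb R^I}\int_{[0,\delta]^m}(\mathbf 1_{\mathcal B}P)(\omega+u_t)\,dt\,d\omega\le v\int_{\mathbb R^I}\sup_{t\in[0,\delta]^m}\Psi(\omega+u_t)^2\,d\omega .$$

Apply the inequality $\sup_{[0,\delta]}h^2\le2\delta^{-1}\int_0^\delta h^2+2\delta\int_0^\delta (h')^2$ in each variable $t_a$. The last integral is then at most

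$$2^m\sum_{S\subset\{1,\dots,m\}}\delta^{2|S|}\Big\|\prod_{a\in S}\partial_{u_a}\Psi\Big\|_{L^2}^2,$$

which is bounded by a constant thanks to (B.1). ∎
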